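\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmx}{\bf Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}{Corollary}[thmx]
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\bigO}{\mathcal{O}}
\newcommand{\IS}{\mathcal{IS}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\HT}{{\rm HT}}
\newcommand{\att}{\Phi_{\rm att}}
\newcommand{\rep}{\Phi_{\rm rep}}
\newcommand{\dbar}{\bar{\partial}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[The Brjuno condition for H\'enon maps]{Near-parabolic renormalization in dimension two and the Brjuno condition for H\'enon maps}
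\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the near-parabolic renormalization of Inou and Shishikura to strongly dissipative holomorphic maps of two variables. We use it to prove that, for a quadratic H\'enon map with small Jacobian, a semi-neutral fixed point of high type is linearizable if and only if its rotation number is a Brjuno number. In the non-Brjuno case every neighborhood of the fixed point contains other periodic orbits. In the Brjuno case we find its distance to the forward Julia set up to a bounded factor.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:Intro}

Let $H$ be a quadratic H\'enon map of $\C^2$ with a fixed point whose eigenvalues are $\lambda=e^{2\pi i\alpha}$ and $\mu$, where $\alpha$ is irrational and $0<|\mu|<1$. In suitable affine coordinates,
\begin{equation}\label{eq:Henon}
H(x,y)=\left(\lambda(x+x^2)+\mu x-\lambda\mu y,\ x\right).
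\end{equation}
The origin is {\it semi-Siegel} if $H$ is linearizable near it, and {\it semi-Cremer} otherwise.

Firsova, Lyubich, Radu, and Tanase \cite{FLRT} constructed hedgehogs at such points. Lyubich, Radu, and Tanase \cite{LRT} then described the local dynamics in both cases, by straightening the map on a center manifold. These results do not say which case occurs for a given map, or whether a semi-Cremer point is accumulated by periodic orbits. For $\mu=0$ both questions are answered by a theorem of Yoccoz \cite{Y}. In this paper we answer them for all small $\mu$ and all rotation numbers of high type.

Let $\alpha_0=\dist(\alpha,\Z)$ and $\alpha_{n+1}=\dist(1/\alpha_n,\Z)$. Put $\beta_{-1}=1$, $\beta_n=\alpha_0\cdots\alpha_n$, and
\[
B(\alpha)=\sum_{n\geq0}\beta_{n-1}\log\frac1{\alpha_n}.
\]
Up to a bounded term, $B(\alpha)$ equals $\sum q_n^{-1}\log q_{n+1}$, where $q_n$ are the denominators of the convergents of $\alpha$ \cite{Y}. We call $\alpha$ a {\it Brjuno number} if $B(\alpha)<\infty$. The set $\HT_\eps$ of numbers of {\it high type} consists of the irrationals with $\alpha_n\leq\eps$ for all $n$.

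\begin{thmx}\label{thm:A}
There exists $\eps>0$ such that, for every $\alpha\in\HT_\eps$ and every $\mu$ with $0<|\mu|\leq\eps$, the following are equivalent:
\begin{itemize}
\item[a)] $H$ is linearizable at the origin;
\item[b)] $\alpha$ is a Brjuno number;
\item[c)] some neighborhood of the origin contains no periodic orbit other than $\{0\}$.
\end{itemize}
\end{thmx}

Theorem \ref{thm:A} extends to families of H\'enon maps of any degree; see Section \ref{sec:higher}.

That b) implies a) is Brjuno's theorem \cite{Brj}. The converse fails for general germs, and P\'erez-Marco \cite{PM1} found non-linearizable germs which satisfy c). In one variable, Cheraghi \cite{Ch} proved the necessity of the Brjuno condition in the Inou--Shishikura class for $\alpha$ of high type, and Dudko, Luo, and Zhang \cite{DLZ} recently proved it for all polynomials. For H\'enon maps, Yoccoz's theorem and potential theory (see \cite{PM2}) show that a given non-Brjuno $\alpha$ is semi-Cremer for all $\mu$ outside a set of capacity zero. The exceptional set depends on $\alpha$, so this gives no information on any particular $\mu\neq0$.

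Let $K^+$ be the set of points with bounded forward orbit, let $J^+=\partial K^+$, and let $J^*$ be the closure of the saddle points. With Theorem \ref{thm:A}, the results of \cite{LRT} apply to explicit maps.

\begin{corx}
If $0<|\mu|\leq \eps$ and $\alpha\in \HT_\eps$ is not a Brjuno number, then the hedgehogs of $H$ at the origin lie in $J^*$, and only the points of the strong stable manifold converge to the origin.
\end{corx}

We also obtain a counterpart of the estimates of Yoccoz \cite{Y} and Buff--Ch\'eritat \cite{BC1} on the size of quadratic Siegel disks.

\begin{thmx}\label{thm:B}
There exists $C>1$ such that, for $0<|\mu|\leq\eps$ and every Brjuno number $\alpha\in\HT_\eps$,
\[
C^{-1}e^{-B(\alpha)}\leq \dist(0,J^+)\leq Ce^{-B(\alpha)}.
\]
\end{thmx}

Both theorems come from a renormalization scheme. Let $\IS$ be the Inou--Shishikura class of parabolic maps $f:U_f\to\C$, recalled in Section \ref{sec:1D}. Let $Q(x)=x+x^2$ and $U_Q=\D_3$, where $\D_r=\{|x|<r\}$. For $0<\eps<1$, denote by $\HH(\eps)$ the set of holomorphic maps $F=(F_1,F_2):U_f\times\D\to\C^2$, with $f\in\IS\cup\{Q\}$, such that:
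\begin{itemize}
\item $F(0)=0$, $F_1(0,y)\equiv0$, and $\partial_xF_1(0)=\lambda=e^{2\pi i\alpha}$ for some $\alpha\in(-\frac12,\frac12]$;
\item the Jacobian of $F$ does not vanish;
\item $|F_1(x,y)-\lambda f(x)|\leq\eps$ and $|F_2(x,y)|\leq\eps$.
\end{itemize}
We call $\alpha$ the rotation number of $F$. The other eigenvalue $\mu=\partial_yF_2(0)$ satisfies $0<|\mu|\leq\eps$. By a {\it cycle} of $F$ we mean a periodic orbit disjoint from the axis $\{x=0\}$.

\begin{thmx}\label{thm:C}
There exist $\eps_0>0$ and $C_0>1$ with the following property. Every $F\in\HH(\eps_0)$ with $0<|\alpha|\leq\eps_0$ has a return map $\RR F$, called its renormalization, such that:
\begin{itemize}
\item[a)] $\RR F\in\HH(|\mu|^2)$, and its rotation number is $-1/\alpha$ modulo $1$.
\item[b)] $F$ has a fixed point with $0<|x|\leq C_0|\alpha|$.
\item[c)] Every cycle $O'$ of $\RR F$ comes from a cycle $O$ of $F$ with
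\[
\min_O|x|\leq C_0|\alpha|\,\min_{O'}|x|^{|\alpha|}.
\]
If $\max_{O'}|x|^{|\alpha|}\leq\frac12$, the same inequality holds with maxima in place of minima.
\end{itemize}
\end{thmx}

Thus maps of high type are infinitely renormalizable, and $\RR^nF$ lies within $|\mu|^{2^n}$ of the one-dimensional class.

Renormalization of dissipative H\'enon maps was developed for period doubling in \cite{CLM}, and for the golden mean rotation number in \cite{GY}, \cite{GRY}. The work closest to Theorem \ref{thm:C} is the semi-parabolic implosion of Bedford, Smillie, and Ueda \cite{BSU}; see also \cite{DL}. There, approximate Fatou coordinates give the limit of high iterates as $\alpha\to0$. To renormalize again we need exact coordinates for $\alpha\neq0$, since the next rotation number can be smaller than any error. The straightening of \cite{LRT} cannot provide the return map either, because the relevant orbits leave the region of partial hyperbolicity. Our main step, Proposition \ref{prop:chart}, is an exact holomorphic linearization of $F$ on a thin tube between the two fixed points. The return map to the quotient of this tube extends holomorphically across the strong stable manifold. The passage from renormalization to small cycles follows the one-dimensional strategy of \cite{Y} and \cite{Ch}.

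Our constant $\eps$ is not explicit. We do not treat general rotation numbers, or Jacobians which are not small.

\section{Parabolic renormalization in one variable}\label{sec:1D}

We recall the facts that we need; see \cite{Sh} for background. Let $f(x)=x+Ax^2+\ldots$, $A\neq0$, be holomorphic on a domain $U_f$. In the coordinate $w=-1/(Ax)$ it has the form $w\mapsto w+1+\bigO(1/w)$. For $R$ large there are Fatou coordinates $\att$ on $\{\Re w>R\}$ and $\rep$ on $\{\Re w<-R\}$. They are univalent, have derivative close to $1$, conjugate $f$ to $z\mapsto z+1$, and identify the orbit space of each half plane with $\C/\Z$.

The {\it horn map} is
\begin{equation}\label{eq:horn}
E(z)=\att\circ f^{l}\circ\rep^{-1}(z-j)+j-l .
\end{equation}
It is defined at $z$ if, for large $j$, the orbit of $\rep^{-1}(z-j)$ stays in $U_f$ and reaches $\{\Re w>R\}$ after some number $l$ of steps. When $\Im z$ is large, this orbit stays in $\{|w|>5R\}$ and passes above $w=0$. The difference $E(z)-z$ has a limit as $\Im z\to+\infty$. Hence $h(e^{2\pi iz})=e^{2\pi iE(z)}$ extends holomorphically to $0$, with $h(0)=0$ and $h'(0)\neq0$.

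Let $P(x)=x(1+x)^2$. Inou and Shishikura define two domains $V\Subset V'$, symmetric about the real axis, which contain $0$ and the critical point $-1/3$, but not the critical point $-1$. Their class is
\[
\IS=\{P\circ\varphi^{-1}:\ \varphi:V\to\C \text{ univalent},\ \varphi(0)=0,\ \varphi'(0)=1\},
\]
with $U_f=\varphi(V)$. It is compact by the Koebe theorem, and invariant under complex conjugation.

\begin{thm}[{\cite[Main Theorem 1]{IS}}; see also \cite{BC2}]\label{thm:IS}
Let $f\in\IS\cup\{Q\}$. Then $f''(0)\neq0$, and the additive constants in $\att$ and $\rep$ can be chosen so that the following holds. There is a univalent map $\psi:V'\to\C$, with $\psi(0)=0$ and $\psi'(0)=1$, such that $h$ is defined on $\psi(V')$ and equals $P\circ\psi^{-1}$ there.
\end{thm}

\section{Exact coordinates between the fixed points}\label{sec:chart}

We prove Theorem \ref{thm:C} by compactness. Using complex conjugation, we may assume $\alpha>0$. If the theorem fails, then for each $k$ there is a map in $\HH(1/k)$ with $0<\alpha\leq1/k$ for which the conclusion fails with $C_0=k$. It therefore suffices to consider a sequence $F_{(k)}\in\HH(\eps_k)$, with $\eps_k\to0$ and with positive rotation numbers tending to $0$, and to prove the conclusion along a subsequence with a fixed constant.

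We fix such a sequence in this section and the next, and drop the index. All statements are for large $k$, and we pass to subsequences freely. Constants $C$ and $\bigO(\cdot)$ are independent of $k$, and $o(1)$ refers to $k\to\infty$. We may assume that $F\to(f,0)$ locally uniformly on $U_f\times\D$, for some $f=x+Ax^2+\ldots$ in $\IS\cup\{Q\}$. Put
\[
m=1/\alpha,\qquad \gamma=2\pi\alpha,\qquad \theta=\arg\mu\in[0,2\pi).
\]

\subsection{A normal form and a covering}
Near $x=0$ write
\[
F_1=a_1(y)x+a_2(y)x^2+\bigO(x^3),\qquad F_2=g(y)+\bigO(x).
\]
We have $|g(y)|\leq\eps_k|y|$. The change of coordinate $x\mapsto x\prod_{j\geq0}\big(a_1(g^j(y))/\lambda\big)$ makes $a_1\equiv\lambda$. After it, the change
\[
x\mapsto x+x^2\sum_{j\geq0}\lambda^{j-1}\big(a_2(g^j(y))-a_2(0)\big)
\]
makes $a_2$ constant. These standard changes (compare \cite{BSU}, \cite{LRT}) tend to the identity, and they multiply $x$ by $1+o(1)$ on bounded sets. So we may assume
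\begin{equation}\label{eq:NF}
F_1(x,y)=\lambda x+A_kx^2+\bigO(x^3),\qquad A_k\to A\neq 0 .
\end{equation}

For small $x$ the equation $y=F_2(x,y)$ has a holomorphic solution $y(x)$. By \eqref{eq:NF} and Rouch\'e's theorem, $F_1(x,y(x))=x$ has a root $x\sim(1-\lambda)/A$. This proves part b) of Theorem \ref{thm:C}.

In the coordinate $w=-\lambda^2/(A_kx)$, the first component of $F$ is $w/\lambda+1+\bigO(1/w)$. As in one variable \cite{Sh}, we lift it by
\[
w=\frac{1-e^{-i\gamma\tau}}{1-e^{-i\gamma}}.
\]
This map has period $m$, semi-conjugates $\tau\mapsto\tau+1$ to $w\mapsto w/\lambda+1$, and tends to the identity as $k\to\infty$. Let $d(\tau)=\min(m,\dist(\tau,m\Z))$. For $\Im\tau>-3m$ we have
\begin{equation}\label{eq:omega}
|x|\asymp\omega(\tau):=e^{-\gamma\Im\tau}/d(\tau),\qquad |dw/d\tau|\asymp e^{\gamma \Im\tau}.
\end{equation}
Let $\Omega=\{d(\tau)>R,\ \Im\tau>-2m\}$, with $R$ large. On $\Omega\times\D_{1/2}$ the map $F$ lifts to a map, denoted by the same letter, of the form
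\[
F(\tau,y)=\big(\tau+1+a(\tau,y),\ F_2(\tau,y)\big).
\]
By \eqref{eq:omega} and the Cauchy estimates on disks of radius $d(\tau)/2$,
\begin{equation}\label{eq:a}
|a|+|\partial_ya|\leq C\omega,\qquad |\partial_\tau a|+|\partial_\tau F_2|\leq Cd^{-2},\qquad \partial_yF_2=o(1),
\end{equation}
with $C$ independent of $R$. We fix $R$ so large that $|a|\leq1/100$ and the next lemma holds.

\begin{lemma}\label{lem:orbits}
Let $(\tau_j,y_j)$ be an orbit segment of length at most $2m$ in $\Omega\times\D_{1/2}$. Then
\[
\tau_j=\tau_0+j+\bigO(\log m),\qquad
\left|\frac{\partial\tau_j}{\partial\tau_0}-1\right|+\left|\frac{\partial\tau_j}{\partial y_0}\right|\leq\frac1{100}.
\]
For fixed $k$, the difference $\tau_j-\tau_0-j$ tends to $0$ uniformly as $\Im\tau_0\to+\infty$.
\end{lemma}

\begin{proof}
Since $\Re\tau_j$ increases by about $1$ at each step, $\sum d(\tau_j)^{-1}=\bigO(\log m)$ and $\sum d(\tau_j)^{-2}=\bigO(1/R)$. The statements on $\tau_j-\tau_0-j$ follow from \eqref{eq:a}. Let $(u_j,v_j)$ be the orbit of a tangent vector with $|u_0|+|v_0|\leq1$. Then
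\[
|u_{j+1}-u_j|\leq Cd(\tau_j)^{-2}|u_j|+\tfrac CR|v_j|,\qquad |v_{j+1}|\leq Cd(\tau_j)^{-2}|u_j|+\tfrac14|v_j|.
\]
For $R$ large this gives in turn $|u_j|+|v_j|\leq2$, $\sum|v_j|\leq2$, and $|u_j-u_0|=\bigO(1/R)$.
\end{proof}

\subsection{Conjugacies on a half strip}
Let $S(\ell,b)=\{|\Re s|<\ell,\ \Im s>-b\}$. In the next two lemmas $S=S(\ell,b)$, where $1\leq\ell\leq20$ and $0\leq\gamma b\leq10$. We put $S'=S\cup(S+1)$, and $\nu$ is a complex number of modulus one. The constants are absolute.

\begin{lemma}\label{lem:linear}
Let $G$ be holomorphic on $S$, with $\|G\|_\gamma:=\sup|G(s)|e^{\gamma\Im s}<\infty$. There is a holomorphic function $u$ on $S'$, depending linearly on $G$, such that
\[
u(s+1)-\nu u(s)=G(s),\qquad \sup|u|\leq C\|G\|_\gamma/\gamma,
\]
and $u\to0$ as $\Im s\to+\infty$.
\end{lemma}

\begin{proof}
It suffices to construct $u$ for $-\frac12<\Re s<\frac32$, since the equation then extends it to $S'$. Let $\chi$ be a smooth function of $\Re s$, equal to $0$ for $\Re s\leq-\frac14$ and to $1$ for $\Re s\geq\frac14$. A smooth solution is
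\[
u_0(s)=\nu^{-1}(\chi(s)-1)G(s)\ \text{ for }\Re s\leq\tfrac12,\qquad u_0(s)=(\chi G)(s-1)\ \text{ for }\Re s\geq\tfrac12 .
\]
Write $\nu=e^{i\vartheta}$ with $0<\vartheta\leq2\pi$, and let $K(z)=2ie^{i\vartheta z}/(e^{2\pi iz}-1)$. Then $K(z+1)=\nu K(z)$, the residue of $K$ at $0$ is $1/\pi$, and $|K(z)|\leq C(1+\dist(z,\Z)^{-1})$. Moreover $K(z)\to0$ as $\Im z\to+\infty$. The function
\[
v(s)=\nu^{-1}\iint_S K(s-t)\,G(t)\,\dbar\chi(t)\,dA(t)
\]
satisfies $v(s+1)=\nu v(s)$, $\dbar v=\dbar u_0$, and $|v|\leq C\|G\|_\gamma/\gamma$. It tends to $0$ as $\Im s\to+\infty$: the part $|s-t|\leq3$ of the integral is $\bigO(\|G\|_\gamma e^{-\gamma\Im s})$, and dominated convergence applies to the rest. Take $u=u_0-v$.
\end{proof}

\begin{lemma}\label{lem:nonlinear}
Let $1\leq\rho\leq1/\gamma$. Let $N(s,Y)=(s+1,\nu Y)+p(s,Y)$ be holomorphic for $\dist(s,S)<4\rho$ and $|Y|<4\rho$, with $|p|\leq\eta e^{-\gamma\Im s}$. If $\eta/(\gamma\rho)$ is small enough, there is a holomorphic map $\Theta={\rm id}+u$ on $S'\times\D$ such that
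\[
N\circ\Theta(s,Y)=\Theta(s+1,\nu Y)\quad\text{for } s\in S,\qquad |u|\leq C\eta/\gamma,
\]
and $u\to0$ uniformly as $\Im s\to+\infty$. The same holds for maps of the variable $s$ alone.
\end{lemma}

\begin{proof}
We work in the Banach algebra of series $\sum u_j(s)Y^j$ with the norm $\sum\sup_{S'}|u_j|$. The equations for $u=(u^1,u^2)$ are
\[
u^1(s+1,\nu Y)-u^1(s,Y)=p^1\circ\Theta,\qquad u^2(s+1,\nu Y)-\nu u^2(s,Y)=p^2\circ\Theta .
\]
Give the right-hand sides the norm $\sum\|G_j\|_\gamma$. Lemma \ref{lem:linear}, applied to each coefficient with a power of $\nu$, yields right inverses of norm at most $C/\gamma$ for the operators on the left.

Suppose that $u^1$ and $u^2$ have norm at most $\rho$. Expand
\[
p\circ\Theta=\sum p_{ij}(s)(u^1)^i(Y+u^2)^j,\qquad \|p_{ij}\|_\gamma\leq C\eta(4\rho)^{-i-j}.
\]
Since $Y+u^2$ has norm at most $2\rho$, the map $u\mapsto p\circ\Theta$ is bounded by $C\eta$ and has Lipschitz constant at most $C\eta/\rho$. The contraction principle gives $u$. Each coefficient of $u$ tends to $0$ as $\Im s\to+\infty$, and the series converges normally, so $u\to0$ uniformly.
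\end{proof}

\subsection{An almost invariant curve}
Center manifolds need not be holomorphic. We use instead a holomorphic curve which is invariant up to a high power of $\mu$.

Let $J$ be the Jacobian of $F$ in the coordinates $(x,y)$. On a fixed bidisk around the origin we have $0<|J|<1$, and $J(0)=\lambda\mu$. Harnack's inequality for $-\log|J|$ gives a fixed $r<1/2$ such that, on $\D_r^2$,
\begin{equation}\label{eq:J}
|J|\leq|\mu|^{2/3},\qquad \left|\log\frac{J(x,y)}{\lambda\mu}\right|\leq C(|x|+|y|)\log\frac1{|\mu|}.
\end{equation}
Let $n=\lfloor\alpha^{-1/4}\rfloor$.

\begin{lemma}\label{lem:curve}
There is a holomorphic function $\xi$ on $\{|x|<\sqrt\alpha/2\}$, with $|\xi(x)|\leq|x|$, such that:
\begin{itemize}
\item[a)] An orbit which spends $n$ steps in $\{|x|<\sqrt\alpha/2,\ |y|<r\}$ ends at a point with $|y-\xi(x)|\leq|\mu|^{n/2}$.
\item[b)] Let $\tilde f(x)=F_1(x,\xi(x))$ and $M(x)=J(x,\xi(x))/\tilde f'(x)$. For $|x|<\sqrt\alpha/4$, the coordinate $e=y-\xi(x)$, $|e|<r/2$, is transformed by $F$ into
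\[
e'=M(x)e+\bigO\big(|\mu|^{n/2}+|e|^2\big).
\]
\end{itemize}
\end{lemma}

\begin{proof}
Let $t_j=\sqrt\alpha\,(1-j/(4n))$ for $0\leq j\leq n+1$, so that $t_j-t_{j+1}\asymp\alpha^{3/4}$. Let $\sigma:\D_{t_j}\to\D_r$ be holomorphic. Then $F_1(x,\sigma(x))=\lambda x+\bigO(\alpha)$. This function takes each value in $\D_{t_{j+1}}$ exactly once, with derivative $\lambda+o(1)$. So the image of the graph of $\sigma$ is, over $\D_{t_{j+1}}$, the graph of a function $T\sigma$ with values in $\D_r$.

Along a segment $\sigma_t$ of such functions, computing $J$ in the basis $(1,\sigma_t')$, $(0,1)$ gives
\begin{equation}\label{eq:var}
\partial_t(T\sigma_t)(x')=\frac{J(x,\sigma_t(x))}{\frac{d}{dx}F_1(x,\sigma_t(x))}\,\partial_t\sigma_t(x),\qquad x'=F_1(x,\sigma_t(x)).
\end{equation}
By \eqref{eq:J}, $T$ contracts the uniform distance by a factor at most $|\mu|^{1/2}$. Put $\xi=T^n(0)$. The inequality $|\sigma(x)|\leq|x|$ is preserved by $T$, because $|F_2|=o(1)(|x|+|y|)$.

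Comparing $\xi$ with $T^n$ of a constant gives a). Comparing it with $T^n(T(0))$ gives $|T\xi-\xi|\leq|\mu|^{n/2}$. Finally, $F_2-(T\xi)\circ F_1$ is a bounded holomorphic function of $e$ which vanishes at $e=0$, and by \eqref{eq:var} its derivative there is $M(x)$. This gives b).
\end{proof}

\subsection{The linearizing chart}
The following chart takes values in the $(\tau,y)$ space. Let
\[
\mathcal A=\{2R<\Re\tau<m/4,\ \Im\tau>-m/2\}\times\D_{1/2}.
\]

\begin{prop}\label{prop:chart}
There is an injective holomorphic map $\Psi$ on $S(9,m)\times\D_{1/2}$ such that
\begin{equation}\label{eq:conj}
F\circ\Psi(s,Y)=\Psi(s+1,e^{i\theta}Y)\qquad\text{for } s\in S(8,m),
\end{equation}
with the following properties.
\begin{itemize}
\item[a)] $\tau\circ\Psi-m/2-s$ is $\bigO(1)$, and it tends to $0$ uniformly as $\Im s\to+\infty$.
\item[b)] $D\Psi=\left(\begin{smallmatrix}1&0\\0&0\end{smallmatrix}\right)+o(1)$. For fixed $k$, the Jacobian of $\Psi$ is bounded away from $0$.
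\item[c)] Follow the orbit of a point of $\mathcal A$ until $\Re\tau$ reaches $3m/4$. For some $j$, its $j$-th point is $\Psi(s,Y)$ with $|\Re s|\leq1$ and $|Y|\leq|\mu|^6$. The numbers $s-j$ and $Ye^{-i\theta s}$ are the same for all points of this segment in $\Psi(S(5,m)\times\D_{1/2})$.
\end{itemize}
\end{prop}

\begin{proof}
{\bf Step 1.} We conjugate $\tilde f$ to a translation. On $m/2+S(m/4,2m)$ we have $|x|\asymp\alpha e^{-\gamma\Im\tau}$, and the lift of $\tilde f$ is $\tau+1+\bigO(\alpha e^{-\gamma\Im\tau})$. Apply Lemma \ref{lem:nonlinear} in one variable, with $S=S(1,3m/2)$, $\rho=m/100$, and $\eta=\bigO(\alpha)$. We obtain
\[
\phi(s)=m/2+s+\bigO(1),\qquad \tilde f(\phi(s))=\phi(s+1),
\]
where the error tends to $0$ as $\Im s\to+\infty$. Iterating $\tilde f^{\pm1}$ extends $\phi$ to $S(m/8,3m/2)$ with the same properties. By the Cauchy estimates, $\phi'=1+\bigO(\alpha)$ on $S(m/16,5m/4)$.

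\smallskip
{\bf Step 2.} We normalize the transverse direction. Since $|g(y)-\mu y|\leq|y|^2$ for $|y|<1/2$, the Koenigs function $\kappa=\lim\mu^{-j}g^j$ exists on $\{|y|<|\mu|/2\}$, and $\kappa(y)=y+\bigO(|y|^2/|\mu|)$. Put $v=\kappa(y-\xi(x))$. For $|v|\leq|\mu|^2$, Lemma \ref{lem:curve} gives $v'-M(x)v=\bigO(|\mu|^{n/2}+|v|^2/|\mu|)$. The left side vanishes on $x=0$, so by the Schwarz Lemma
\begin{equation}\label{eq:v}
v'=M(x)v+\bigO\Big(|x|\,\alpha^{-1/2}\big(|\mu|^{n/2}+|v|^2/|\mu|\big)\Big).
\end{equation}

By \eqref{eq:J}, $\log(M(x)/\mu)=\bigO(|x|\log(1/|\mu|))$. Regard $M$ as a function of $s$ through $\tau=\phi(s)$. Lemma \ref{lem:linear} gives a function $q$ on $S(20,5m/4)$ with
\[
M=\mu\,e^{q(s+1)-q(s)},\qquad q=\bigO(\log(1/|\mu|)).
\]
Define coordinates $(s,Y)$ by
\begin{equation}\label{eq:sY}
\tau=\phi(s),\qquad v=|\mu|^{n/4}\,|\mu|^{s}e^{q(s)}\,Y .
\end{equation}
The factor $|\mu|^se^{q(s)}$ has modulus between $|\mu|^{C}$ and $|\mu|^{-C}$, whereas $n\to\infty$. Let $s\in S(15,m+6)$ and $|Y|<4$. The bound on $\partial_ya$ in \eqref{eq:a} gives $s'=s+1+\bigO(|x||v|)$. Together with \eqref{eq:v}, this shows that $F$ takes the form
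\[
(s,Y)\mapsto(s+1,e^{i\theta}Y)+\bigO\big(|\mu|^{n/8}e^{-\gamma\Im s}\big).
\]

\smallskip
{\bf Step 3.} We remove the error. Since $n=\lfloor\alpha^{-1/4}\rfloor$, we have $|\mu|^{n/8}/\gamma=\bigO(|\mu|^{7})$. Lemma \ref{lem:nonlinear}, with $S=S(10,m+1)$ and $\rho=1$, gives an exact conjugacy $\Theta={\rm id}+\bigO(|\mu|^7)$. On $S(9,m)\times\D_{1/2}$ it is $C^1$-close to the identity, hence injective, and its image contains $S(8,m-1)\times\D_{1/4}$. Let $\Psi$ be $\Theta$ followed by the change of coordinates \eqref{eq:sY}. Then \eqref{eq:conj}, a), and b) hold.

By Lemma \ref{lem:orbits}, an orbit starting in $\mathcal A$ stays in $\{\Im\tau>-3m/4\}$ during the time considered in c). Since its steps and $\phi'$ are close to $1$, it has a point with $-4\leq\Re\phi^{-1}(\tau)\leq-2$. The $n$ preceding points have $|x|=\bigO(\alpha)$ and $|y|<r$. By Lemma \ref{lem:curve} a), this point is $\Psi(s,Y)$ with $|Y|\leq|\mu|^6$, and by \eqref{eq:conj} one of the next iterates has $|\Re s|\leq1$. Once the orbit has entered $\Psi(S(5,m)\times\D_{1/2})$, it is described by \eqref{eq:conj} until $\Re s>7$, and afterwards it stays to the right of this set. This proves c).
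\end{proof}

\section{The renormalization}\label{sec:ren}

\subsection{Convergence to Fatou coordinates}
Recall that $\tau$ converges, on compact sets, to the coordinate $w$ of Section \ref{sec:1D}. We normalize the Fatou coordinates of $f$ as in Theorem \ref{thm:IS}. We will use twice that a holomorphic function on $\C/\Z$ with bounded derivative is constant.

For a point of $\mathcal A$, let $I=s-j$, with $s$ and $j$ as in Proposition \ref{prop:chart} c). The function $I$ is holomorphic, and $I\circ F=I+1$.

\begin{lemma}\label{lem:in}
There are constants $c'=c'(k)$ such that $I-c'$ converges locally uniformly on $\{\Re\tau>3R\}\times\D_{1/2}$. The limit equals $\att$ on $y=0$.
\end{lemma}

\begin{proof}
We have $I=\tau_j-j-m/2+\bigO(1)$ for any $j$ with $\Re\tau_j=m/2+\bigO(1)$. By Lemma \ref{lem:orbits}, $I$ changes by $\bigO(1)$ when $\tau$ moves by at most $1$ and $y$ moves in $\D_{1/2}$. So $\partial_\tau I$ is bounded, and after subtracting constants we may assume that $I$ converges. On $y=0$ the limit conjugates $f$ to $z\mapsto z+1$. Its difference with $\att$ is thus a function on the attracting cylinder with bounded derivative, hence a constant.
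\end{proof}

Let $\Psi^-=\Psi-(m,0)$. This is another lift of the same chart, located near $\Re\tau=-m/2$.

\begin{lemma}\label{lem:out}
There are integers $j_0=j_0(k)$ and numbers $c=c(k)$, with $|\Re c|\leq1$ and $c=\bigO(\log m)$, such that the following holds. For every compact set $X\subset\{|\Re z|\leq2\}$ and every sufficiently large fixed $j$,
\[
F^{j_0-j}\circ\Psi^-(c+z,Y)\longrightarrow\big(\rep^{-1}(z-j),0\big)
\]
uniformly on $X\times\D_{1/2}$, and the intermediate iterates lie in $\Omega\times\D_{1/2}$.
\end{lemma}

\begin{proof}
For real $t=\bigO(\log m)$, consider the first point with $\Re\tau\geq-4R$ in the orbit of $\Psi^-(it,0)$. Its imaginary part is $t+\bigO(\log m)$, and as a function of $t$ it is continuous up to jumps of size at most $1/100$. So there are $c=it=\bigO(\log m)$ and $j_0$ such that $F^{j_0}\Psi^-(c,0)$ has $|\tau+4R|\leq2$.

For $z$ in the sector $\Sigma=\{\Re z\leq-|\Im z|\}$, put
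\[
L(z)=\tau\circ F^{j_0+l}\circ\Psi^-(c+z-l,0),\qquad l\in\Z,\quad |\Re z-l|<2 .
\]
By \eqref{eq:conj}, this does not depend on $l$. As long as $\Re L(z)<-2R$, the orbit lies over $\Omega$, so $|L'-1|\leq1/20$ by Lemma \ref{lem:orbits} and Proposition \ref{prop:chart} b). This inequality in turn keeps $\Re L\leq-4R+2$ along each ray of $\Sigma$. By continuity, $L$ is defined and satisfies both inequalities on any given compact part of $\Sigma$.

We may assume that $L$ converges. The limit satisfies $L(z+1)=f(L(z))$. Hence $\rep(L(z))-z$ is periodic with bounded derivative, and so it is constant. We make this constant zero by a bounded change of $c$, and then absorb the integer part of $\Re c$ into $j_0$. This proves the lemma for $Y=0$. By Lemma \ref{lem:orbits} and Proposition \ref{prop:chart} b), changing $Y$ moves the whole orbit by $o(1)$.
\end{proof}

\subsection{The return map}
Let $\psi$ and $h$ be given by Theorem \ref{thm:IS}. Choose a domain $V''$ with $V\Subset V''\Subset V'$, and put $U=\psi(V'')$. Fix $\rho_0>0$ such that $4\rho_0\max(1,|W|)<1$ for $W\in U$. For $|\Re z|\leq2$, $W=e^{2\pi iz}\in U$, and $|Z|<2$, define
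\[
p(z,Z)=\Psi^-\big(c+z,\ \rho_0Ze^{i\theta z}\big).
\]
This makes sense because $|e^{i\theta z}|=|W|^{\theta/2\pi}\leq\max(1,|W|)$. By \eqref{eq:conj} we have $F(p(z,Z))=p(z+1,Z)$. So $(W,Z)$ are coordinates on a space of orbits.

\begin{lemma}\label{lem:return}
The orbit of $p(z,Z)$ reaches $\mathcal A$, at some time $N$. The function
\[
\mathcal E(z,Z)=I\big(F^N(p(z,Z))\big)-N-c
\]
is holomorphic, and there are constants $c''=c''(k)$ such that $\mathcal E(z,Z)-c''\to E(z)$ locally uniformly. If $\Im z$ exceeds a fixed number $t_0$, the orbit stays over $\Omega$. For fixed $k$, we have $\mathcal E(z,Z)-z\to-m$ uniformly as $\Im z\to+\infty$.
\end{lemma}

\begin{proof}
Choose $t_0$ so large that, for $\Im z\geq t_0$, the $f$-orbit in \eqref{eq:horn} stays in $\{|w|>5R\}$ and passes above $w=0$.

The points with $\Im z\leq t_0+1$ and $W\in\overline U$ form a compact subset of the domain of $E$. We can use the same $j$ and $l$ in \eqref{eq:horn} for all of them, and require that the orbits end in $\{\Re w>4R\}$. These orbit segments stay in a compact subset of $U_f$. By Lemma \ref{lem:out} and the convergence $F\to(f,0)$, the $F$-orbit of $p(z,Z)$ follows them from time $j_0-j$ to time $N=j_0-j+l$. During this time we use the coordinates $(x,y)$, and we lift the endpoint to $\mathcal A$ by the branch of $\tau$ close to $w$. Lemma \ref{lem:in} now gives $\mathcal E=E+c'-c-j_0+o(1)$.

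For $t_0\leq\Im z\leq t_0+1$ the lifted orbit stays over $\Omega$, and it has a point with $|\Re\tau|\leq1$ and $\Im\tau\geq4R$. Since $|a|\leq1/100$, it lies in
\[
\Omega^+=\{\Im\tau\geq2R-|\Re\tau|/50\}.
\]
Now increase $\Im z$, and follow the orbit for at most $9m/8$ steps. As long as it stays over $\Omega$, Lemma \ref{lem:orbits} shows that $|\Re\tau|<3m/4$, and that each of its points moves with velocity within $1/20$ of $i$. Such a motion preserves $\Omega^+$, so the orbit never leaves $\Omega$. This defines $\mathcal E$ for all $\Im z\geq t_0$, and the two definitions agree on their overlap. As $t_0$ can be taken arbitrarily large, the convergence holds on every compact set.

Suppose that the orbit is at $\Psi(s',Y')$ at time $N'$, so that $\mathcal E=s'-N'-c$. By Lemma \ref{lem:orbits} and Proposition \ref{prop:chart} a), the difference between $m/2+s'$ and $(-m/2+c+z)+N'$ tends to $0$ as $\Im z\to+\infty$. This is the last assertion.
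\end{proof}

Let $\Psi(s',Y')$, $|\Re s'|\leq1$, be the point of this orbit given by Proposition \ref{prop:chart} c). We define the return map $G(W,Z)=(W',Z')$ by
\[
W'=e^{2\pi i(s'-c)}=e^{2\pi i\mathcal E(z,Z)},\qquad Z'=\rho_0^{-1}Y'e^{-i\theta(s'-c)}.
\]
It is well defined and holomorphic on $(U-\{0\})\times\D_2$. Let $\lambda'=e^{-2\pi i/\alpha}$.

\begin{prop}\label{prop:G}
The map $G=(G_1,G_2)$ extends holomorphically to $U\times\D_2$, with non-vanishing Jacobian. We have $G_1(0,Z)=0$ and $\partial_WG_1(0,Z)=\lambda'$. On compact sets,
\[
G_1-\lambda'h=o(1),\qquad G_2=\bigO(|\mu|^6).
\]
\end{prop}

\begin{proof}
By Lemma \ref{lem:return}, $G_1/W\to\lambda'$ as $W\to0$. So $G_1$ extends, with the stated values on the axis. The functions $e^{-2\pi ic''}G_1/W$ converge to $h(W)/W$ away from the axis, and hence across it by the maximum principle. Since $h'(0)=1$, we get $e^{-2\pi ic''}\lambda'\to1$. Thus $G_1-\lambda'h=o(1)$.

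Proposition \ref{prop:chart} c) gives
\[
|G_2|\leq\rho_0^{-1}|\mu|^6\,|G_1|^{-\theta/2\pi}.
\]
For fixed $k$ the exponent $\theta/2\pi$ is less than $1$, so the singularity of $G_2$ along the axis is removable. On compact sets away from the axis, $G_1$ is bounded away from $0$ uniformly in $k$. Hence $G_2=\bigO(|\mu|^6)$ there, and the maximum principle extends this bound across the axis.

Off the axis, $G$ is a composition of local biholomorphisms. Fix $k$ and let $\Im z\to+\infty$. The map $(s,Y)\mapsto(s',Y')$ is composed of $\Psi^-$, at most $2m$ iterates of $F$, and $\Psi^{-1}$, so its Jacobian stays bounded away from $0$. Moreover
\[
dW\wedge dZ=2\pi i\rho_0^{-1}e^{i(2\pi-\theta)z}\,dz\wedge dY,
\]
and $\Im(s'-c-z)\to0$. So the Jacobian of $G$ is bounded away from $0$ near the axis.
\end{proof}

\subsection{Proof of Theorem \ref{thm:C}}
The map $G_2(0,\cdot)$ has a fixed point $Z_0=\bigO(|\mu|^6)$. Let $\tilde h=G_1(\cdot,Z_0)/\lambda'$. Then $\tilde h(0)=0$, $\tilde h'(0)=1$, and $\tilde h\circ\psi\to P$ on $V''$. The only critical point of $P$ in $V''$ is $-1/3$, and it is simple. After rescaling $W$ by a factor $1+o(1)$, we may assume that the corresponding critical value of $\tilde h$ is $P(-1/3)$.

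The equation $\tilde h\circ\psi\circ\chi=P$ then has a solution $\chi={\rm id}+o(1)$ on a neighborhood of $\overline V$. Away from $-1/3$ it is given by the inverse function theorem. Near $-1/3$ we subtract the critical value from both sides and take square roots. The local solutions agree because they are close to the identity. The map $\chi$ is univalent on $V$, with $\chi(0)=0$ and $\chi'(0)=1$. Therefore the restriction of $\tilde h$ to $\psi(\chi(V))$ belongs to $\IS$.

Let $\RR F$ be the map $G$ written in the coordinates $x=W$, $y=(Z-Z_0)/|\mu|^3$, and restricted to $\psi(\chi(V))\times\D$. By Proposition \ref{prop:G} and the Cauchy estimates,
\[
\RR F(x,y)=(\lambda'\tilde h(x),0)+\bigO(|\mu|^3).
\]
So $\RR F\in\HH(|\mu|^2)$ for large $k$. This proves a). Part b) was proved after \eqref{eq:NF}.

Let $O'$ be a cycle of $\RR F$. Each of its points $(W,Z)$ determines an orbit segment of $F$, which leads from $p(z,Z)$ to a point representing $G(W,Z)$. Two representatives of the same point differ by at most four iterates of $F$, and the segments are much longer. So they join into a cycle $O$ of $F$. By \eqref{eq:omega}, the point $p(z,Z)$ has
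\[
|x|\asymp\alpha e^{-\gamma\Im(c+z)}\asymp\alpha|W|^{\alpha},
\]
since $\gamma c=o(1)$. This gives the inequality for the minima. If $|W|^\alpha\leq1/2$, then $\Im z\geq m/10$. The segment then stays over $\Omega$, and $\Im\tau=\Im z+\bigO(\log m)$ along it by Lemma \ref{lem:orbits}. So $|x|\asymp\alpha|W|^\alpha$ on the whole segment. This gives the inequality for the maxima, and completes the proof. \qed

\section{Dynamical consequences of Theorem \ref{thm:C}}\label{sec:cons}

We first bring the H\'enon map \eqref{eq:Henon} into the class $\HH(\eps_0)$. Let $\delta=|\mu|^{1/2}$. In the coordinate $\hat y=\delta y$ the map is
\[
(x,\hat y)\mapsto\big(\lambda Q(x)+\mu x-\lambda\mu\delta^{-1}\hat y,\ \delta x\big).
\]
A graph $x=\sigma(\hat y)$ is invariant if
\[
(\lambda+\mu)\sigma=\lambda\mu\delta^{-1}\hat y-\lambda\sigma^2+\sigma(\delta\sigma).
\]
For small $\delta$, the contraction principle solves this equation among holomorphic functions on $\D$ with $\sigma(0)=0$ and $|\sigma|\leq2\delta$. In the coordinates $\hat x=x-\sigma(\hat y)$ and $\hat y$, the map $H$ becomes a map $F\in\HH(C\delta)$. We choose $\eps\leq\min(\eps_0,1/10)$ so that $F\in\HH(\eps_0)$ whenever $|\mu|\leq\eps$.

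Let $\alpha\in\HT_\eps$. By Theorem \ref{thm:C} a), all the renormalizations $\RR^nF$ are defined and belong to $\HH(\eps_0)$, and $\RR^nF$ has rotation number $\pm\alpha_n$. Let $O_{n,n}$ be the fixed point of $\RR^nF$ given by Theorem \ref{thm:C} b). For $j<n$, let $O_{j,n}$ be the cycle of $\RR^jF$ obtained from it by repeated use of c). Put $S_{-1}=0$ and
\[
S_n=\sum_{i=0}^n\beta_{i-1}\log\frac1{C_0\alpha_i},\qquad r_{j,n}=\exp\left(-\frac{S_n-S_{j-1}}{\beta_{j-1}}\right).
\]
Then $r_{n,n}=C_0\alpha_n$ and $r_{j,n}=C_0\alpha_j\,r_{j+1,n}^{\alpha_j}$. By descending induction on $j$,
\begin{equation}\label{eq:min}
\min_{O_{0,n}}|\hat x|\leq r_{0,n}=e^{-S_n}.
\end{equation}
Since $\sum\beta_{i-1}\leq2$, the number $S_n$ differs from the corresponding partial sum of $B(\alpha)$ by at most $2\log C_0$.

\medskip
\noindent\textbf{Proof of Theorem \ref{thm:A}.}
We know from \cite{Brj} that b) implies a), and a) implies c) because the linear part has no periodic point other than $0$.

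Suppose that $B(\alpha)=\infty$. Then $T_n=S_n-\sum_{i=0}^{n-1}\beta_{i-1}$ tends to infinity, so there are infinitely many $n$ with $T_n\geq T_j$ for all $j<n$. For such $n$ and every $j<n$ we have $S_n-S_j\geq\beta_{j-1}$, that is,
\[
r_{j+1,n}^{\alpha_j}\leq e^{-1}<\tfrac12 .
\]
The second part of Theorem \ref{thm:C} c) therefore applies at each step of the induction, and $|\hat x|\leq e^{-S_n}$ on the whole cycle $O_{0,n}$. In the original coordinates, an orbit $(x_i,x_{i-1})$ satisfies $|x_i|\leq|\hat x_i|+2|\mu||x_{i-1}|$. Hence $O_{0,n}$ lies in the bidisk of radius $2e^{-S_n}$, and c) fails. \qed

\medskip
\noindent\textbf{Proof of Theorem \ref{thm:B}.}
The lower bound follows from the classical majorant method. We look for $\varphi(\zeta)=\zeta+\sum_{n\geq2}\varphi_n\zeta^n$ such that $\zeta\mapsto(\varphi(\zeta),\varphi(\zeta/\lambda))$ conjugates the rotation by $\lambda$ to $H$. This means
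\[
(\lambda^n-\lambda)(1-\mu\lambda^{-n})\,\varphi_n=\lambda\sum_{j=1}^{n-1}\varphi_j\varphi_{n-j}.
\]
Davie's lemma \cite{Da}, \cite{CM} provides a superadditive sequence $K(n)$, with $K(0)=0$, such that
\[
-\log|\lambda^n-1|\leq K(n)-K(n-1),\qquad K(n)\leq n\,(B(\alpha)+C).
\]
By induction, $|\varphi_n|$ is at most $2^{n-1}e^{K(n-1)}$ times the $(n-1)$-st Catalan number. So $|\varphi'-1|\leq1/10$ on a disk $\D_\rho$ with $\rho\asymp e^{-B(\alpha)}$.

Write $x=\varphi(\zeta)$ and $y=\varphi(\zeta/\lambda)+\eta$. The image of this point is $(\varphi(\lambda\zeta)-\lambda\mu\eta,\ \varphi(\zeta))$, so its coordinates satisfy
\[
|\zeta'-\lambda\zeta|\leq2|\mu\eta|,\qquad |\eta'|\leq3|\mu\eta|\leq|\eta|/2 .
\]
Every orbit starting in the ball of radius $\rho/10$ is thus asymptotic to an orbit in the Siegel disk. This ball lies in a component $\mathcal B$ of the interior of $K^+$, which proves the lower bound.

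The origin is the only periodic point in $\mathcal B$. Indeed, for any $q\geq1$ the averages $\frac1N\sum_{j<N}H^{jq}$ form a normal family on $\mathcal B$. They converge to $0$ near the origin, by the mean value property of $\varphi$, and hence on all of $\mathcal B$. But they fix every point of period $q$.

It remains to find periodic points near the origin. For large $n$, inequality \eqref{eq:min} gives a periodic point with $0<|\hat x|\leq t$, where $t\asymp e^{-B(\alpha)}$. We may assume that $t$ is small, since the periodic points of the maps $H$ are uniformly bounded. Near the axis,
\[
|\hat x'|\leq|\hat x|\,(1+C|\hat x|+C|\hat y|),\qquad |\hat y'|\leq(|\hat x|+|\hat y|)/4 .
\]
By induction, $|\hat x_j|=\bigO(t)$ and $|\hat y_j|\leq4^{-j}+\bigO(t)$ for $j\leq\log(1/t)+2$. The last two of these iterates have $|x|=\bigO(t)$, so the last one is at distance $\bigO(t)$ from the origin in the original coordinates. It is not in $\mathcal B$, and $\partial\mathcal B\subset J^+$. This proves the upper bound. \qed

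\section{A generalization to higher degrees}\label{sec:higher}

\begin{thmx}\label{thm:D}
Let $f(x)=x+Ax^2+\ldots$, $A\neq0$, be a polynomial whose immediate parabolic basin at $0$ contains exactly one critical point, counted with multiplicity. Then Theorem \ref{thm:A} holds for the H\'enon maps
\[
(x,y)\mapsto(\lambda f(x)+\mu x-\lambda\mu y,\ x),
\]
with a constant $\eps$ which depends on $f$.
\end{thmx}

\begin{proof}
On their immediate basins, $f$ and $Q$ are conformally conjugate. As a consequence, their maps $h$, restricted to the components of their domains around $0$, differ only by a conformal isomorphism between these components and a linear map in the range \cite{LY}, \cite{Che}. So $f$ satisfies the conclusion of Theorem \ref{thm:IS}, with $U_f$ any disk containing its filled Julia set. Sections \ref{sec:chart} and \ref{sec:ren} use no other property of $Q$. Hence Theorem \ref{thm:C} remains true when $f$ and its complex conjugate are added to $\IS\cup\{Q\}$. The proof of Theorem \ref{thm:A} then applies, with $f(\sigma)-\sigma$ in place of $\sigma^2$ in the equation for the invariant graph.
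\end{proof}

\end{document}
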